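\documentclass{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Aff}{\mathbb A}
\newcommand{\sO}{\mathcal O}
\newcommand{\sA}{\mathcal A}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\sS}{\mathcal S}
\newcommand{\sU}{\mathcal U}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}
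\DeclareMathOperator{\Spl}{Spl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\depth}{depth}

\begin{document}

\title[Moduli of sheaves on a rational surface]{Birational type of the moduli spaces of sheaves on a rational surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14J60, 14D20, 14E08, 14J26, 14M20}
\keywords{Moduli of sheaves, Rational surface, Rationality}

\begin{abstract}
We prove that every irreducible component of a moduli space of stable torsion free sheaves on a rational surface is rational, or birational to the product of an affine space with the space of pairs of $h\times h$ matrices up to conjugation. Here $h$ divides the rank, the first Chern class and the Euler characteristic. There is no assumption on the surface, the polarization or the Chern classes. In particular all components are unirational, and they are rational if the rank is at most four or the invariants are coprime.
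\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective rational surface with an ample divisor $H$. The moduli space
$$
M^s_H(v)=\{E \mid E \hbox{ an $H$-stable torsion free sheaf on $X$ of class } v\}/\cong
$$
is an open subscheme of the projective moduli space $M_H(v)$ of Gieseker semistable sheaves. Here
$$
v=(r,c_1,\chi)\in K_0(X)\cong \ZZ\oplus\Pic X\oplus \ZZ,\qquad r>0,
$$
records the rank, the first Chern class and the Euler characteristic. Following \cite{S3} we write $\depth v$ for the largest integer which divides $v$ in $K_0(X)$. For the general theory we refer to \cite{HL}.

\begin{definition}
A variety $M$ is rational if it is birational to an affine space, stably rational if some product $M\times\Aff^m$ is rational, and unirational if it is dominated by a rational variety.
\end{definition}

It is an old question whether the moduli spaces of bundles on a rational surface are again rational, see \cite{CM} and \cite{ACM}. It is tied to the varieties
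$$
Z_h=(\End\CC^h\oplus\End\CC^h)/\!\!/\GL_h,\qquad \dim Z_h=h^2+1,
$$
of pairs of matrices up to simultaneous conjugation. By work of Procesi \cite{P}, Formanek \cite{F1}, \cite{F2}, Bessenrodt and Le Bruyn \cite{BL} and Schofield \cite{S1},
\begin{equation}\label{Zh}
Z_h \hbox{ is }
\left\{
\begin{array}{ll}
\hbox{rational} & \hbox{if } h\le 4,\\
\hbox{stably rational} & \hbox{if $h$ divides } 420.
\end{array}
\right.
\end{equation}
For the plane, after many partial results (see for instance \cite{ES}, \cite{Ma}, \cite{K}), Schofield obtained the following classification.

\begin{theorem}[Schofield, \cite{S3}]
A nonempty moduli space of stable bundles of class $v$ on $\PP^2$ is birational to a space of tuples of $h\times h$ matrices up to simultaneous conjugation, where $h=\depth v$.
\end{theorem}

On an arbitrary rational surface, Costa and Mir\'o-Roig \cite{CM} proved rationality in rank two for $c_2\gg0$. Aprodu, Costa and Mir\'o-Roig \cite{ACM} showed that the components in rank two are rational or stably rational. In any rank, Walter \cite{W} proved that $M_H(v)$ is irreducible if $H\cdot(K_X+f)<0$, where $f$ is the fiber of a ruling. Without such a condition the deformations may be obstructed. In fact Coskun and Huizenga \cite{CH} found moduli spaces on blow-ups of $\PP^2$ which are disconnected and have components of different dimensions. We do not know of an earlier result which gives even the unirationality of all components in rank $r\ge3$.\medskip

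In Theorem \ref{main} we treat all $X$, $H$ and $v$. For every irreducible component $M$ of $M^s_H(v)$, with its reduced structure, we find a divisor $h$ of $\depth v$ such that
$$
M \hbox{ is birational to }
\left\{
\begin{array}{ll}
\Aff^{\dim M} & \hbox{if } h=1,\\
Z_h\times\Aff^{\dim M-h^2-1} & \hbox{if } h\ge2.
\end{array}
\right.
$$
So the question has a positive answer in rank $r\le4$, and in every rank if $\depth v\le 4$. In general it is equivalent to the rationality of the varieties $Z_h$, on which we prove nothing new. The only consequence of stability which we use is that the sheaves are simple.

Our plan is to build a general member of $M$ by successive extensions, taken in an order in which no obstruction occurs, and to follow the generic object together with its endomorphism algebra through each step. The language for this is set up in Section 2, and the proofs are given in Section 3.

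Several ingredients are known. The filtration of a sheaf by its splitting type on the generic fiber appears in \cite{B}, \cite{ACM} and \cite{Mo}, and the description of a general sheaf in the proof of Proposition \ref{isotypic} follows Walter \cite{W}. The steps in the proof of Proposition \ref{adjoin} are generic versions of the reductions of matrix problems due to Roiter, Drozd and Belitskii, see \cite{D} and \cite{Se}. For representations of quivers the resulting birational classification is due to Schofield \cite{S2}. The use of weights of vector bundles in rationality proofs goes back to King and Schofield \cite{KS}, and was put in terms of stacks by Hoffmann \cite{H}.

\section{Preliminaries and Notations}

All stacks are algebraic with affine diagonal, and locally of finite type over $\CC$ or over a finitely generated extension of $\CC$. Irreducible components carry their reduced structure. We denote by $\Spl(v)$ the algebraic space of simple torsion free sheaves of class $v$ on $X$, see \cite{AK}. It contains $M_H^s(v)$ as an open subspace for every $H$.

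An integral stack has a dense open substack which is a gerbe over a variety $U$, see \cite{St}. We call the fiber over the generic point of $U$ the \emph{generic gerbe} of the stack. We will use three standard facts about a gerbe over a field of characteristic zero:
\begin{itemize}
\item every coherent sheaf on it is a vector bundle,
\item a vector bundle on which the automorphism groups act trivially is trivial,
\item if the automorphism groups are reductive, then every exact sequence of vector bundles splits.
\end{itemize}

\begin{definition}
A \emph{linear gerbe} is a gerbe $\sG$ over a finitely generated extension of $\CC$, together with a vector bundle $\Lambda$ of associative unital algebras on $\sG$ and an identification of the inertia group of $\sG$ with the group of units $\Lambda^\times$. A morphism of linear gerbes is a morphism of stacks over $\CC$ whose maps on automorphism groups come from algebra homomorphisms.
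\end{definition}

The generic gerbe of an integral stack of sheaves, of filtered sheaves, or of vector spaces with linear maps is linear, with $\Lambda$ the endomorphism algebra.

Let $J\subset\Lambda$ be the radical. It is the kernel of the trace form, hence a subbundle. Dividing all automorphism groups by $1+J$, see \cite[Appendix A]{AOV}, we get a linear gerbe $\overline\sG$ over the same field, with the semisimple algebra $\Lambda/J$. A morphism of gerbes over a field which is bijective on automorphism groups is an isomorphism. Therefore a morphism $(\sG',\Lambda')\to(\sG,\Lambda)$ of linear gerbes over the same field satisfies
\begin{equation}\label{ss}
\Lambda'\to\Lambda/J \hbox{ is surjective with nilpotent kernel}\quad\Longrightarrow\quad \overline{\sG'}\cong\overline\sG .
\end{equation}

A \emph{bimodule} on $\sG$ is a vector bundle $B$ with the structure of a $\Lambda\otimes\Lambda^{\rm op}$-module, such that an automorphism $\lambda\in\Lambda^\times$ acts on $B$ by $b\mapsto\lambda b\lambda^{-1}$. An \emph{affine bimodule} under $B$ is the preimage $P$ of $1$ in an exact sequence of bimodules
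$$
0\longrightarrow B\longrightarrow \widehat B\longrightarrow\Lambda\longrightarrow0 .
$$
The split sequence gives $P=B$. The total space of $P$ is an integral stack, and the automorphisms of a point $p\in P$ are the units of the algebra
$$
\Lambda_p=\{\lambda\in\Lambda\mid \lambda p=p\lambda\}.
$$
So the generic gerbe of $P$ is linear. We denote it by $\sG[P]$.\medskip

For $V=\CC^n$ with $n\geq1$ we consider the three stacks
\begin{align*}
\sA^0_n&=[\,\mathrm{point}/\GL(V)],\\
\sA^1_n&=[\{T\in\End V\}/\GL(V)],\\
\sA^2_n&=[\{(T,S)\mid T\in \End V \hbox{ has distinct eigenvalues},\ S\in[T,\End V]\}/\GL(V)].
\end{align*}
If $T$ has distinct eigenvalues, then
\begin{equation}\label{diag}
\End V=\CC[T]\oplus[T,\End V]
\end{equation}
is the decomposition into diagonal and off-diagonal matrices with respect to an eigenbasis. The generic endomorphism algebras of the three stacks are $\End V$, $\CC[T]$ and $\CC$, so they are semisimple. Let $Y_n$ be a variety over which a dense open substack of $\sA_n^2$ is a gerbe. Writing an arbitrary matrix as $S+c_0+c_1T+\ldots+c_{n-1}T^{n-1}$, we see that
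\begin{equation}\label{YZ}
Z_n \hbox{ is birational to } Y_n\times\Aff^n,\qquad \dim Y_n=n^2-n+1 .
\end{equation}

\begin{definition}
A linear gerbe $\sG$ is \emph{standard of size $N$ and depth $h$} if $\overline\sG$ is isomorphic to the generic gerbe of a product
\begin{equation}\label{product}
\Aff^s\times\sA^{\varepsilon_1}_{n_1}\times\ldots\times\sA^{\varepsilon_k}_{n_k},\qquad s\ge0,\quad \varepsilon_i\in\{0,1,2\},
\end{equation}
with $n_1+\ldots+n_k=N$ and $\gcd(n_1,\ldots,n_k)=h$. We use the same words for an integral stack with generic gerbe $\sG$.
\end{definition}

Factors with $n_i=0$ are always omitted. A product of two standard stacks over $\CC$ of depths $h'$ and $h''$ is standard of depth $\gcd(h',h'')$. We write $V_i$, $T_i$, $S_i$ for the data on the $i$-th factor of (\ref{product}).

\begin{lemma}\label{rank}
Let $B$ be a vector bundle on the generic gerbe of (\ref{product}) and let $I\subset\{1,\ldots,k\}$. Suppose that for each $i\in I$ the scalars in $\GL(V_i)$ act on $B$ with weight $1$ or with weight $-1$. Then $\prod_{i\in I}n_i$ divides $\rk B$.
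\end{lemma}

\begin{proof}
Put $G=\prod\GL(V_i)$ and $W=\CC^s\oplus\bigoplus(\End V_i)^{\oplus\varepsilon_i}$. By (\ref{diag}) there is a dominant rational map from $[W/G]$ to (\ref{product}). So $B$ gives an equivariant bundle on a dense invariant open subset of $W$, which we extend to an equivariant coherent sheaf $\mathcal B$ on $W$. The center of $G$ acts trivially on $W$. Hence, after passing to a direct summand, we may assume that the scalars act on $\mathcal B$ with the given weights. Since $W$ is smooth at the fixed point $0$, we have
$$
\rk B=\sum_j(-1)^j\dim\Tor_j(\mathcal B,\CC_0),
$$
and the spaces on the right are representations of $G$ with the given weights. Irreducible representations of $G$ are tensor products, so it remains to see that a representation of $\GL_n$ of weight $\pm1$ has dimension $d$ divisible by $n$. The group $\GL_n$ contains two matrices whose commutator is a primitive $n$-th root of unity $\zeta$. Taking determinants in the representation gives $\zeta^d=1$.
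\end{proof}

\begin{lemma}\label{simple}
Let $B$ be a simple bimodule on the generic gerbe of (\ref{product}). Then one of the following holds:
\begin{itemize}
\item[(a)] the automorphism groups act trivially on $B$,
\item[(b)] $B\cong\End V_i$ with $\varepsilon_i=0$, or $B\cong[T_i,\End V_i]$ with $\varepsilon_i=1$,
\item[(c)] $B\cong\Hom(V_i,V_j)$ with $i\neq j$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\Lambda=\Lambda_1\times\ldots\times\Lambda_k$ with $\Lambda_i\subset\End V_i$. Since $B$ is simple, it is a module over $\Lambda_j\otimes\Lambda_i^{\rm op}$ for one pair $(i,j)$. At a geometric point this algebra is semisimple and acts faithfully on $\Hom(V_i,V_j)$. So the bundle of bimodule homomorphisms $\Hom(V_i,V_j)\to B$ is not zero. The automorphism groups act trivially on this bundle, hence it has a nonzero section. Thus $B$ is a quotient of $\Hom(V_i,V_j)$.

If $i\ne j$, then $n_in_j$ divides $\rk B$ by Lemma \ref{rank}, and we get (c). Let $i=j$. If $\varepsilon_i=0$, then $\End V_i$ is simple and we get (b). If $\varepsilon_i=2$, then $\Lambda_i$ consists of scalars and we get (a). If $\varepsilon_i=1$, then a geometric fiber of $\End V_i$ is a sum of pairwise nonisomorphic one-dimensional bimodules, indexed by the ordered pairs of eigenvalues of $T_i$. The Galois group of the characteristic polynomial is the full symmetric group. It is transitive on the pairs of equal eigenvalues and on the pairs of distinct eigenvalues. So the nonzero summands in (\ref{diag}) are simple, and $B$ is one of them. The first gives (a) and the second gives (b).
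\end{proof}

Finally we need the stack of coherent sheaves of rank $r>0$ and fixed degree on $\PP^1$. It is smooth of dimension $-r^2$. The stack of torsion sheaves of length $\ell$ is smooth and irreducible of dimension $0$, and contains $\sA^1_\ell$ as an open substack. Hence the sheaves whose torsion has length $\ell$ and whose locally free quotient is a given bundle $G$ form a stratum of codimension
\begin{equation}\label{codim}
\dim\Ext^1(G,G)+r\ell .
\end{equation}
In particular the balanced bundle $\sO(a)^p\oplus\sO(a+1)^q$ is open and dense. In degree $0$ the sheaves with $H^1\neq0$ have codimension at least two. Indeed, for such a sheaf $G$ has a summand of degree $\le-2$. If $\ell=0$, then $G$ also has a summand of positive degree, so the first term of (\ref{codim}) is at least two. If $\ell>0$, then $r\ell\ge2$, because $r=\ell=1$ forces $G=\sO(-1)$.

\section{Construction}

Every rational surface other than $\PP^2$ is an iterated blow-up of a Hirzebruch surface. Until Theorem \ref{main} we assume that $X$ is given in this way, and we denote by
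$$
\pi\colon X\longrightarrow\PP^1
$$
the ruling and by $f$ a fiber. We call a torsion free sheaf \emph{isotypic of degree $a$} if its restriction to the generic fiber is a sum of copies of $\sO(a)$. The isotypic sheaves of class $v$ form an open substack $\sU(v)$ of the stack of coherent sheaves on $X$.

Let $E$ be any torsion free sheaf. The Harder--Narasimhan filtration of $E$ on the generic fiber extends uniquely to a filtration
\begin{equation}\label{filt}
0=E_0\subset E_1\subset\ldots\subset E_l=E
\end{equation}
whose quotients $F_i=E_i/E_{i-1}$ are torsion free. They are isotypic of degrees $a_1>\ldots>a_l$, and every endomorphism of $E$ preserves (\ref{filt}). We call the sequence $\tau=(v_1,\ldots,v_l)$ of the classes of the $F_i$ the \emph{type} of $E$.

Since $K_X\cdot f=-2$, restriction to the generic fiber and Serre duality give
\begin{equation}\label{van1}
\Ext^2(F_i,E_{i-1})=\Hom(E_{i-1},F_i(K_X))^*=0 .
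\end{equation}
In the same way
\begin{equation}\label{van2}
\Ext^2(F,F(-D))=0
\end{equation}
for every isotypic sheaf $F$ and every divisor $D$ supported in fibers. The group $\Ext^2(E,E)$ need not vanish, but it plays no role if we choose the data in the following order:
\begin{enumerate}
\item Choose a bundle $V$ and a torsion sheaf $T$ on $\PP^1$, and an extension of $\pi^*T\otimes\sO(-1)$ by $\pi^*V$ on the Hirzebruch surface. Here $\sO(-1)$ is a line bundle of degree $-1$ on the fibers.
\item At each blow-up, with exceptional curve $e$, choose an extension of a sum of copies of $\sO_e(-1)$ by the pullback of the sheaf obtained so far.
\item Using (1), (2) and twists by line bundles, produce $F_1,\ldots,F_l$.
\item For $i=2,\ldots,l$ choose an extension $E_i$ of $F_i$ by $E_{i-1}$.
\end{enumerate}
We will see that the general member of every component arises in this way. To find the birational type we have to divide by isomorphisms after each choice. The intermediate sheaves need not be simple, and their automorphism groups need not be reductive. The next proposition takes care of this.

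\begin{proposition}\label{adjoin}
Let $\sG$ be standard of size $N$ and depth $h$, and let $P$ be an affine bimodule on $\sG$. Then $\sG[P]$ is standard of size at most $N$ and of depth $h$.
\end{proposition}

\begin{proof}
Let $P$ be given by $0\to B\to\widehat B\to\Lambda\to0$. We use induction on $N$ and, for fixed $N$, on $\rk B$. The case $B=0$ is trivial.

Suppose that $B$ has a sub-bimodule $0\ne B'\neq B$. Then $P_1=P/B'$ is an affine bimodule under $B/B'$. Let $\Lambda_1$ be the algebra of $\sG[P_1]$ and let $p_1$ be the tautological section of $P_1$ over $\sG[P_1]$. Since $\Lambda_1$ commutes with $p_1$, the bundle
$$
\{(b,\lambda)\in\widehat B\oplus\Lambda_1\mid b\equiv\lambda p_1 \bmod B'\}
$$
is a bimodule on $\sG[P_1]$, and it is an extension of $\Lambda_1$ by $B'$. The corresponding affine bimodule $P'$ is the fiber of $P\to P_1$ over $p_1$. Hence $\sG[P]=\sG[P_1][P']$, and we conclude by applying the induction hypothesis twice.

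So we may assume that $B$ is simple. Then $JB=BJ=0$, because $J$ is nilpotent. Therefore the map
$$
\partial\colon J\longrightarrow B,\qquad \rho\longmapsto\rho p-p\rho,
$$
does not depend on $p\in P$, and is defined on $\sG$. It is a homomorphism of bimodules, since
$$
\partial(\lambda\rho)=\lambda\,\partial\rho+(\lambda p-p\lambda)\rho=\lambda\,\partial\rho
$$
and similarly on the other side. The group $1+J$ acts on $P$ by the translations
$$
(1+\rho)\,p\,(1+\rho)^{-1}=p+\partial\rho .
$$

If $\partial\neq0$, then $\partial$ is surjective. So $1+J$ is transitive on the fibers of $P$, and $P$ is a gerbe over the same field as $\sG$. For every $\lambda\in\Lambda$ there is a $\rho\in J$ with $\lambda p-p\lambda=\partial\rho$, that is, with $\lambda-\rho\in\Lambda_p$. Thus $\Lambda_p\to\Lambda/J$ is surjective with nilpotent kernel, and $\overline{\sG[P]}\cong\overline\sG$ by (\ref{ss}).

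If $\partial=0$, then $1+J$ acts trivially on $B$ and on $P$, so both descend to $\overline\sG$. There the automorphism groups are reductive, and the $B$-torsor $P$ has a section $p_0$. It is fixed by $\Lambda^\times$, hence it commutes with $\Lambda$. Translation by $p_0$ identifies $P$ with $B$, compatibly with the algebras $\Lambda_p$. The morphism $\sG[B]\to\overline\sG[B]$ is a base change of $\sG\to\overline\sG$, and it is surjective on algebras with kernel $J$. By (\ref{ss}) we may therefore assume that $\sG$ is the generic gerbe of (\ref{product}) and that $P=B$.

Now we go through the cases of Lemma \ref{simple}. In case (a) the bundle $B$ is trivial, and $s$ is replaced by $s+\rk B$. In case (b) the number $\varepsilon_i$ is replaced by $\varepsilon_i+1$. In both cases the size and the depth are unchanged.

In case (c) we add a general map $b\colon V_i\to V_j$ to those of the matrices $T_i,S_i,T_j,S_j$ which are present. We get the same stack if we choose $b$ first and the matrices afterwards. So let $\sG'$ be the generic gerbe of
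$$
\Aff^s\times[\Hom(V_i,V_j)/\GL(V_i)\times\GL(V_j)]\times\prod_{t\neq i,j}\sA^{\varepsilon_t}_{n_t}.
$$
The maps of maximal rank form an open orbit. Such a map is the direct sum of $m=\min(n_i,n_j)$ copies of the identity $\CC\to\CC$ and of $m'=|n_i-n_j|$ copies of either $\CC\to0$ or $0\to\CC$. Its endomorphism algebra modulo the radical is $\End\CC^m\times\End\CC^{m'}$. Hence $\sG'$ is standard, with $\sA^0_m\times\sA^0_{m'}$ in place of the $i$-th and the $j$-th factor. It has size $N-m<N$, and it has depth $h$ because $\gcd(m,m')=\gcd(n_i,n_j)$.

We recover $\sG[B]$ from $\sG'$ by adjoining successively
$$
T_i\in\End V_i,\quad S_i\in[T_i,\End V_i],\quad T_j\in\End V_j,\quad S_j\in[T_j,\End V_j],
$$
as far as they are present. Each of these spaces is a bimodule on the gerbe reached before. For the second and the fourth this holds because at that stage the algebra commutes with $T_i$ and $T_j$, respectively. By the induction hypothesis on $N$, all these gerbes are standard of size less than $N$ and of depth $h$.
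\end{proof}

In the next lemma a \emph{stack of filtered sheaves} is an open substack of the stack of coherent sheaves on $X$ with a filtration of given length, possibly one. Its algebra $\Lambda$ consists of the endomorphisms which preserve the filtration.

\begin{lemma}\label{ext}
Let $\sS$ and $\sQ$ be smooth irreducible stacks of filtered sheaves, which are standard of depths $h'$ and $h''$. Suppose that $\Ext^2(Q,S)=0$ for all $S\in\sS$ and $Q\in\sQ$. Then the stack $\sE$ of exact sequences
$$
0\longrightarrow S\longrightarrow E\longrightarrow Q\longrightarrow0
$$
is smooth and irreducible of dimension $\dim\sS+\dim\sQ-\chi(Q,S)$, and it is standard of depth $\gcd(h',h'')$.
\end{lemma}

\begin{proof}
By the vanishing of $\Ext^2$, the complex $R\Hom(Q,S)$ is locally on $\sS\times\sQ$ represented by a map of vector bundles $W^0\to W^1$, and $\sE$ is locally the quotient $[W^1/W^0]$. This gives the first assertion.

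Let $(\sG,\Lambda)$ be the generic gerbe of $\sS\times\sQ$. Then $B=\Ext^1(Q,S)$ is a bimodule on $\sG$, where the endomorphisms of $S$ act from the left and those of $Q$ from the right. Over $\sG$ the extension class makes $\sE$ a gerbe over the total space of $B$. The endomorphism algebra of a sequence with class $b$ maps onto $\Lambda_b$, and the kernel $\Hom(Q,S)$ has square zero. By (\ref{ss}) it suffices to show that $\sG[B]$ is standard of depth $\gcd(h',h'')$. This is Proposition \ref{adjoin}.
\end{proof}

\begin{proposition}\label{isotypic}
If $\sU(v)$ is not empty, then it is smooth and irreducible of dimension $-\chi(v,v)$, and it is standard of depth equal to $\depth v$.
\end{proposition}

\begin{proof}
Smoothness and the dimension follow from (\ref{van2}) with $D=0$. Let $\Gamma\cong\PP^1$ be a curve contained in a fiber. Since our sheaves are torsion free, restriction defines a morphism from $\sU(v)$ to the stack of coherent sheaves on $\Gamma$. Its differential
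$$
\Ext^1(F,F)\longrightarrow\Ext^1(F,F|_\Gamma)=\Ext^1_\Gamma(F|_\Gamma,F|_\Gamma)
$$
is surjective by (\ref{van2}) with $D=\Gamma$. So the restriction morphism is smooth. We now use induction on the number of blow-ups. We are free to twist by line bundles, since this changes neither the stack nor $\depth v$.

Let $X$ be a Hirzebruch surface. After a twist the sheaves in $\sU(v)$ are trivial on the generic fiber. By the discussion after (\ref{codim}), for each $t\in\PP^1$ the sheaves with $H^1(F|_{\pi^{-1}(t)})\neq0$ have codimension at least two in $\sU(v)$. Letting $t$ vary, we see that the open substack $\sU^\circ$ where $R^1\pi_*F=0$ is dense. For $F\in\sU^\circ$ the sheaf $V=\pi_*F$ is a bundle of rank $r$, whose formation commutes with base change. The map $\pi^*V\to F$ is generically an isomorphism, hence injective. Its cokernel $Q$ is a torsion sheaf with $R\pi_*Q=0$. By the projective bundle formula \cite{O}, such sheaves are exactly the sheaves $\pi^*T\otimes\sO(-1)$ with $T$ a torsion sheaf on $\PP^1$. So we have a canonical sequence
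$$
0\longrightarrow\pi^*V\longrightarrow F\longrightarrow\pi^*T\otimes\sO(-1)\longrightarrow0,
$$
also in families. Conversely, for any such sequence $R\pi_*F=V$, and the first map is the canonical one. The classes of $\sO$, $\sO_f$, $\sO(-1)$ and $\sO_f(-1)$ form a basis of $K_0(X)$, and
$$
v=r\,[\sO]+d\,[\sO_f]+n\,[\sO_f(-1)],\qquad d=\deg V,\quad n=\mathrm{length}\,T .
$$
Thus $d$ and $n$ are determined by $v$, and $\depth v=\gcd(r,d,n)$. It follows that $\sU^\circ$ is the open substack of the stack of these sequences where $F$ is torsion free.

The general $V$ is $\sO(a)^p\oplus\sO(a+1)^q$. Its endomorphism algebra modulo the radical is $\End\CC^p\times\End\CC^q$, so the stack of the sheaves $\pi^*V$ is standard of depth $\gcd(p,q)=\gcd(r,d)$. The stack of the sheaves $Q$ contains $\sA^1_n$ as a dense open substack, so it is standard of depth $n$. Moreover
$$
\Ext^2(Q,\pi^*V)=\Hom(\pi^*V,Q(K_X))^*=0,
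$$
because $Q(K_X)$ is an iterated extension of sheaves $\sO_f(-3)$. Now the claim follows from Lemma \ref{ext}.

For the induction step let $\sigma\colon X\to X'$ be the last blow-up, with center $x$ and exceptional curve $e$. We apply the smoothness of the restriction to $\Gamma=e$. After a twist by a multiple of $e$, there is a dense open substack $\sU^\circ\subset\sU(v)$ defined by
$$
F|_e\cong\sO_e^{\,r-b}\oplus\sO_e(-1)^b,\qquad 0\le b<r,
$$
where $b$ depends only on $v$. Such an $F$ is locally free along $e$, and it has a unique quotient isomorphic to $\sO_e(-1)^b$. Since $e^2=-1$, the restriction of the kernel to $e$ is an extension of $\sO_e^{\,r-b}$ by $\sO_e^{\,b}$, hence trivial. The pullback $\sigma^*$ identifies the stack of sheaves on $X'$ which are locally free at $x$ with the stack of sheaves on $X$ which are locally free along $e$ and trivial on $e$. So we have a canonical sequence
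$$
0\longrightarrow\sigma^*F'\longrightarrow F\longrightarrow\sO_e(-1)^b\longrightarrow0,
$$
in which $F'$ is isotypic on $X'$ and locally free at $x$, and $\sU^\circ$ is an open substack of the stack of these sequences. We have
$$
K_0(X)=\sigma^*K_0(X')\oplus\ZZ\,[\sO_e(-1)].
$$
Hence the class $v'$ of $F'$ is determined by $v$, and $\depth v=\gcd(\depth v',b)$. The sheaf $\sO_e(-1)^b$ is rigid and its stack is $\sA^0_b$. Finally
$$
\Ext^2(\sO_e(-1),\sigma^*F')=\Hom(\sigma^*F',\sO_e(-2))^*=0 .
$$
We conclude by the induction hypothesis and Lemma \ref{ext}.
\end{proof}

\begin{theorem}\label{main}
Let $X$ be a smooth complex projective rational surface, let $v\in K_0(X)$ have positive rank, and let $M$ be an irreducible component of $\Spl(v)$, or of $M_H^s(v)$ for any ample $H$. Then there is a divisor $h$ of $\depth v$ with the following property. If $h=1$, then $M$ is rational. If $h\ge2$, then $\dim M\geq h^2+1$ and $M$ is birational to
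$$
Z_h\times\Aff^{\dim M-h^2-1}.
$$
For $X\neq\PP^2$ we can take $h=\gcd(\depth v_1,\ldots,\depth v_l)$, where $(v_1,\ldots,v_l)$ is the type of a general member of $M$.
\end{theorem}

\begin{proof}
It suffices to treat $\Spl(v)$. Let $M^\circ\subset M$ be a nonempty affine open subset which meets no other component. If $X=\PP^2$, we blow up a point $x$ at which some member of $M^\circ$ is locally free. The pullback identifies the simple sheaves which are locally free at $x$ with an open subspace of the space of simple sheaves on the blow-up, and it preserves the depth. So we may assume that $X\ne\PP^2$.

For a type $\tau=(v_1,\ldots,v_l)$ let $\sF(\tau)$ be the stack of filtered sheaves (\ref{filt}) with $F_i\in\sU(v_i)$. By Proposition \ref{isotypic}, the vanishing (\ref{van1}) and repeated use of Lemma \ref{ext}, this stack is smooth and irreducible, and it is standard of depth
$$
h(\tau)=\gcd(\depth v_1,\ldots,\depth v_l).
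$$
Since the Euler form is bilinear, we also get
\begin{equation}\label{dim}
\dim\sF(\tau)=-\sum_{j\le i}\chi(v_i,v_j)\equiv0\pmod{h(\tau)^2}.
\end{equation}

Every point of $M^\circ$ comes from some $\sF(\tau)$. There are countably many types, and each $\sF(\tau)$ is a countable union of stacks of finite type. As $\CC$ is uncountable, there is a type $\tau$ such that the open substack $\sF^\circ\subset\sF(\tau)$ of sheaves in $M^\circ$ dominates $M^\circ$. After shrinking, $\sF^\circ$ is a gerbe over a variety $U$, and we get a dominant morphism $U\to M^\circ$. It is injective on closed points, because the filtration (\ref{filt}) is unique. Hence it is birational.

Put $h=h(\tau)$. It divides $v=v_1+\ldots+v_l$. The sheaves in $\sF^\circ$ are simple, so the algebra of the generic gerbe has rank one. Therefore the product (\ref{product}) for $\sF(\tau)$ has the form $\Aff^s\times\sA^\varepsilon_h$, and $\varepsilon=2$ if $h\geq2$. For $h=1$ this shows that $M$ is rational. For $h\ge2$ it shows that $M$ is birational to $\Aff^s\times Y_h$. Then
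$$
s+h^2-h+1=\dim M=\dim\sF(\tau)+1\equiv1\pmod{h^2}
$$
by (\ref{dim}). So $s\equiv h\pmod{h^2}$, and in particular $s\ge h$. By (\ref{YZ}) the component $M$ is birational to $Z_h\times\Aff^{s-h}$.
\end{proof}

\begin{corollary}
Let $X$ be a smooth complex projective rational surface, $H$ an ample divisor and $v$ a class of rank $r>0$.
\begin{enumerate}
\item Every irreducible component of $M^s_H(v)$ is rational if $\depth v\le4$, and stably rational if $\depth v$ divides $420$.
\item Every irreducible component of $M_H(v)$ is unirational. It is rational if $r\le4$, and stably rational if $r\le7$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first part follows from Theorem \ref{main} and (\ref{Zh}). So does the second part for the components of $M^s_H(v)$, since $h\le r$ and $Z_h$ is unirational.

The points of $M_H(v)$ correspond to direct sums of stable sheaves. Hence any component of $M_H(v)$ is the closure of the image of a direct sum morphism
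$$
\mathrm{Sym}^{m_1}M_1\times\ldots\times\mathrm{Sym}^{m_k}M_k\longrightarrow M_H(v),
$$
where $M_1,\ldots,M_k$ are distinct components of moduli spaces of stable sheaves of rank at most $r$. This morphism becomes injective when we remove the mutual intersections of the $M_i$, so it is birational onto the component. Symmetric powers of rational varieties are rational by \cite{Mat}, and therefore those of unirational varieties are unirational. For $\dim M_i>0$ the variety $\mathrm{Sym}^m(M_i\times\Aff^n)$ is generically a vector bundle over $\mathrm{Sym}^mM_i$, so stable rationality is preserved as well.
\end{proof}

\begin{remark}
By Lemma \ref{rank}, the number $h$ in the proof of Theorem \ref{main} is the least rank of a nonzero vector bundle of weight one on the generic gerbe. In particular $h=1$ if and only if a dense open subset of $M$ carries a universal sheaf.

Every $Z_h$ with $h\geq2$ occurs. The moduli space of stable bundles on $\PP^2$ with $r=c_2=h$ and $c_1=0$ has depth $h$ and dimension $h^2+1$, and it is birational to $Z_h$ by \cite{K}, \cite{S3}. So the rationality of all components of all $M_H^s(v)$ on rational surfaces is equivalent to the rationality of all $Z_h$.
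\end{remark}

\end{document}
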